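# Infinitely many embedded minimal hyperspheres in every round sphere of dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$, the round sphere $\mathbb S^n$ contains infinitely many pairwise non-congruent embedded minimal hypersurfaces diffeomorphic to $S^{n-1}$. They converge to the union of an equator and a Clifford hypersurface. The proof adapts Ketover's min-max construction with a side-exchanging symmetry group and uses no computer.

## 1. Introduction

Chern's spherical Bernstein problem [Ch] asks whether an embedded minimal hypersphere in $\mathbb S^n$ must be an equator. The following was known.

* For $n=3$ it must (Almgren [Alm], Calabi [Ca]).
* For $n\in\{4,5,6,7,8,10,12,14\}$ there are infinitely many non-congruent examples (Hsiang [Hs]). See [CS, WWZ] for other constructions in low dimensions.
* For every even $n\geq4$ there is a non-equatorial example (Tomter [To], after [FK, HSt]).
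* For every odd $n\ge9$ there is a non-equatorial example, by a recent computer-assisted proof reported by Qin, Wang and Zhou [QWZ].
* For every $n\ge4$ there are infinitely many *immersed* examples (Hsiang–Tomter [HT]).

To my knowledge, infinitely many *embedded* examples were known only in Hsiang's eight dimensions. His families oscillate about unstable isoparametric cones, which exist only in low dimensions. For $O(p)\times O(q)$ symmetry with $p,q\ge4$, the equator is the only example in $\mathbb S^{p+q}$ [CLW]. We settle the question of infinitude in all dimensions.

Write
$$\mathbb S^n\subset\{(w,y,u,z)\in\mathbb C\times\mathbb C\times\mathbb R^{n-4}\times\mathbb R\},\qquad E=\{z=0\},\qquad M=\{|w|^2=\tfrac1{n-1}\}.$$
Thus $E$ is an equator and $M\cong S^1\times S^{n-2}$ is a minimal Clifford hypersurface.

**Theorem.** *Let $n\ge4$. For every sufficiently large integer $k$ there is a smooth embedded minimal hypersurface $\Sigma_k\subset\mathbb S^n$ diffeomorphic to $S^{n-1}$, and $\Sigma_k\to E+M$ as varifolds. In particular, $\mathbb S^n$ contains infinitely many pairwise non-congruent embedded minimal hyperspheres, with uniformly bounded area.*

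*For even $k$, $\Sigma_k$ is antipodally invariant, and its quotient is an embedded minimal $\mathbb{RP}^{n-1}$ in $\mathbb{RP}^n$.*

**The idea.** Ketover [Ke] desingularizes the union of a disk and the critical catenoid in $B^3$. He sweeps a family of annuli across the fixed disk and imposes a dihedral group containing elements that exchange the two sides of the surface. The axes of these elements lie on the surface and become dense in the disk. An isoperimetric inequality bounds the width from below.

We sweep the parallels of $M$ across $E$ in the same way. The dihedral group is replaced by an extension of a circle acting with weights $(1,k)$. As $k$ grows, this forces twisting instead of genus. The topological model is
$$A(|w|)\,z+\varepsilon\operatorname{Re}(\bar w^ky)=0,$$
where $A$ vanishes on $M$. For fixed $w$ this equation is linear, and for that reason it defines a sphere for every $k$.

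Min-max theory gives no general control of regularity or topology in these dimensions, so we prove both directly. Sections 3 and 4 solve a localized min-max problem, in the spirit of White [Wh] and De Philippis–Pigati [DP]. Sections 5 and 6 describe the solution above and at the scale $1/k$. Section 7 identifies it with the model. Weighted circle actions were used by T. Wang [Wa] to construct Seifert fibred minimal hypersurfaces in $\mathbb S^4$, and a side-exchanging involution also appears in [QWZ].

## 2. Notation and tools

Constants $C,c>0$ are independent of $k$. In compactness arguments we pass to subsequences without comment. Put $v=(y,u,z)$, $H=\{z>0\}$ and $L=E\cap M$.

**The Jacobi operator** of $M$ is $J=\Delta+2(n-1)$. On products of spherical harmonics of degree $i$ in $w$ and $j$ in $v$, the eigenvalue of $-\Delta$ is
$$(n-1)\Big(i^2+\frac{j(j+n-3)}{n-2}\Big).\tag{1}$$
So $\ker J$ consists of the functions of bidegree $(1,1)$. If $i,j$ are even and not both zero, (1) exceeds $2(n-1)$.

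**Coordinates.** Let $\alpha_0=\arcsin\big((n-1)^{-1/2}\big)$, and let $x=\arcsin|w|-\alpha_0$ be the signed distance to $M$. Fix a small $x_0>0$. The normal geodesics of $M$, called *$x$-lines*, identify $\{|x|<4x_0\}$ with $(-4x_0,4x_0)\times M$. On $M$ use the coordinates
$$\xi=\Big(\frac w{|w|},\frac{(y,u)}{|(y,u)|}\Big)\in S^1\times S^{n-3}\cong L,\qquad t=\frac{z\cos\alpha_0}{|(y,u)|},$$
with $t=\pm\infty$ where $(y,u)=0$. The $x$, $\xi$ and $t$ directions are orthogonal. Along $L$ the metric is $dx^2+g_L+dt^2$.

Let $Z=\chi(x)\partial_x$, where $0\le\chi\le1$ is supported in $\{|x|<x_0\}$ and equals $1$ on $\{|x|\le x_0/2\}$. Let $\psi_r$ be the flow of $Z$.

**Symmetries.** Let $G_k$ be generated by $O(n-4)$ acting on $u$ and by the maps
$$(w,y)\mapsto(e^{i\theta}w,e^{ik\theta}y),\qquad (w,y)\mapsto(\bar w,\bar y).$$
It commutes with $\sigma(w,y,u,z)=(w,-y,u,-z)$. Put
$$D_k=E\cap\{\operatorname{Re}(\bar w^ky)>0\},\qquad \Gamma_k=E\cap\{\operatorname{Re}(\bar w^ky)=0\}.$$
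The group $G_k$ preserves $H$ and $D_k$, while $\sigma$ exchanges $D_k$ and $E\setminus\overline{D_k}$. The flow $\psi_r$ preserves $H$ and $D_k$, and commutes with $G_k$, $\sigma$ and $z\mapsto-z$.

In coordinates, $\Gamma_k=\{t=0,\ \varphi(\xi)=0\}$, where
$$\varphi=\frac{\operatorname{Re}(\bar w^ky)}{|w|^k\,|(y,u)|}$$
has $0$ as a regular value. We use two facts repeatedly.

**(S1)** Every point of $E$ is within $\pi/k$ of $\Gamma_k$, and $1_{D_k}\rightharpoonup\frac12$ weakly on $E$. Indeed, rotating $w$ by $\pi/k$ exchanges $D_k$ and its complement.

**(S2)** Every $p\in\Gamma_k$ is fixed by an element $\iota_p\in\sigma G_k$ whose fixed set lies in $\Gamma_k$. It preserves $x$ and reverses $t$. Indeed, take a conjugate of $(w,y,u,z)\mapsto(\bar w,-\bar y,u,-z)$ by the circle.

**The functional.** Orient $E$ as $\partial H$. For a set $\Omega\subset H$ of finite perimeter, put
$$T(\Omega)=\partial[\![\Omega]\!]-[\![D_k]\!],\qquad F_k(\Omega)=\mathbf M(T(\Omega))=\operatorname{Per}(\Omega;H)+\int_E|\operatorname{tr}1_\Omega-1_{D_k}|.$$
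We write $|T|$ for the varifold of a current $T$.

Suppose $S=\partial(f[\![\mathbb S^n]\!])-[\![D_k]\!]$ with $f$ an integer-valued $BV$ function. Let $\Omega_f=\{p\in H: f(p)-f(\bar p)\ge1\}$, where $\bar p$ is the mirror image of $p$ in $E$. Then
$$F_k(\psi_r\Omega_f)\le\mathbf M(\psi_{r\#}S)\quad\text{for all }r.\tag{2}$$
To see this, push forward by the 1-Lipschitz fold $z\mapsto|z|$, and then truncate the multiplicity to $[0,1]$. Neither operation increases mass, and both commute with $\psi_r$.

**Quoted results.** We use monotonicity, the standard compactness and interior regularity theory of minimizing and almost minimizing boundaries [Gi, Ma], and the following theorems.

* *Allard* [All]. Stationary integral varifolds converging to a smooth hypersurface of multiplicity one converge smoothly. A point of density one is regular. The convergence statement also holds in $C^1$ up to the boundary for minimizing currents whose multiplicity-one boundaries converge smoothly.
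* *Hardt–Simon* [HSi]. A codimension-one area-minimizing current of multiplicity one, with smooth embedded boundary of multiplicity one, is a smooth hypersurface with boundary near that boundary.
* *Solomon–White* [SW]. If the support of a stationary varifold lies on one side of a connected smooth minimal hypersurface and touches it, then it contains it.
* *Simon* [Si]. If the boundaries of two nested perimeter-minimizing sets meet at a point, they coincide near that point.

## 3. A local isoperimetric inequality

Let $A_0=\{x>0\}$. Call a set *symmetric* if it is invariant under $w\mapsto-w$ and under $v\mapsto-v$.

**Lemma 1.** *There is $\delta_0>0$ with the following property. If $A$ is symmetric, $|A|=|A_0|$, $|A\triangle A_0|\le\delta_0$ and $\operatorname{Per}A\le\operatorname{Per}A_0$, then $A=A_0$ up to a null set.*

*Proof.* We use the selection principle of [CL, AFM]. Suppose $A_j$ are counterexamples with $0<d_j=|A_j\triangle A_0|\to0$. Fix $\Lambda>\Lambda_0=\sup|\operatorname{div}Z|$. Let $B_j$ minimize
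$$I_j(B)=\operatorname{Per}B+\Lambda\big||B|-|A_0|\big|+\Lambda\big||B\triangle A_0|-d_j\big|$$
among symmetric sets. Then $I_j(B_j)\le I_j(A_j)\le\operatorname{Per}A_0$. The divergence theorem for $Z$ gives $\operatorname{Per}B\ge\operatorname{Per}A_0-\Lambda_0|B\triangle A_0|$ for every $B$. Hence $B_j\to A_0$ in $L^1$.

We have $\operatorname{Per}B_j\le\operatorname{Per}B+2\Lambda|B\triangle B_j|$ for symmetric $B$. The same follows for all $B$ by averaging $1_B$ over the symmetries and applying the coarea formula. By the regularity theory of almost minimizers, $\partial B_j$ is a graph $x=g_j$ with $g_j\to0$ in $C^1(M)$.

The function $g_j$ is even in $w$ and in $v$, so (1) gives
$$\operatorname{Per}B_j\ge\operatorname{Per}A_0+c\|g_j\|_{H^1}^2-C\Big(\int g_j\Big)^2 .$$
Also $|B_j|-|A_0|=-\int g_j+O(\int g_j^2)$. For large $j$ we therefore get
$$I_j(B_j)\ge\operatorname{Per}A_0+\tfrac c2\|g_j\|_{H^1}^2+\Lambda\big||B_j\triangle A_0|-d_j\big|.$$
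This forces $g_j=0$ and then $d_j=0$, a contradiction. ∎

## 4. The min-max construction

Let $\Omega_*=A_0\cap H$.

**Proposition 2.** *For large $k$ there are $G_k$-invariant sets $\Omega_k\subset H$ such that, with $T_k=T(\Omega_k)$ and $V_k=|T_k|+\sigma_\#|T_k|$:*

*(a) $\Omega_k\to\Omega_*$ in $L^1$, and $V_k\to E+M$;*

*(b) $V_k$ is stationary in $\mathbb S^n$;*

*(c) $F_k(\Omega_k)\le F_k(\Omega')+C\rho^n$ whenever $\Omega'\subset H$, $\Omega'\triangle\Omega_k\Subset B_\rho(p)$ and $\rho\le c$. Here $\Omega'$ need not be invariant.*

*Proof.* For small $|r|$,
$$a(r):=F_k(\psi_r\Omega_*)=\tfrac12\operatorname{Area}\{x=r\}+\tfrac12\operatorname{Area}E .$$
This is independent of $k$, and $a'(0)=0>a''(0)$. Fix a small $r_0$ with $a''<0$ on $[-3r_0,3r_0]$.

By the intermediate value theorem, we can fix $\delta>0$ such that each $\Omega\subset H$ with $|\Omega\triangle\Omega_*|\le\delta$ admits $r$ with
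$$|r|\le r_0/2,\qquad|\psi_r\Omega|=|\Omega_*|,\qquad|\psi_r\Omega\triangle\Omega_*|\le\delta_0/2.\tag{3}$$
Minimize
$$\mathfrak m_k(\Omega)=\max_{|r|\le r_0}F_k(\psi_r\Omega)$$
over $G_k$-invariant sets $\Omega\subset H$ with $|\Omega\triangle\Omega_*|\le\delta$. The functional is lower semicontinuous in $L^1$ and controls perimeter, so a minimizer $\Omega_k'$ exists. It satisfies $\mathfrak m_k(\Omega_k')\le a(0)$. Let $\Omega_k''=\psi_r\Omega_k'$ with $r$ as in (3). Then $F_k(\Omega_k'')\le a(0)$.

**Proof of (a).** Take subsequential limits $\Omega_k''\to\Omega$ and $|T(\Omega_k'')|\to W$. In $H$ we have $\|W\|\ge|D1_\Omega|$.

Let $\vartheta\ge0$ be continuous on $E$. Extend it constantly along meridians, and let $e_0$ be their unit tangent. For almost every small latitude $\beta$, the slices $(\Omega_k'')_\beta$, viewed as subsets of $E$, converge in $L^1$. Slicing along meridians gives
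$$\int_{\{0\le\text{latitude}\le\beta\}}\vartheta\,|\langle\nu,e_0\rangle|\,d\|T(\Omega_k'')\|\ \ge\ \cos^{n-1}\!\beta\int_E\vartheta\,\big|1_{(\Omega_k'')_\beta}-1_{D_k}\big| .$$
By (S1) the last integral tends to $\frac12\int_E\vartheta$. Letting $\beta\to0$, we obtain
$$\int_E\vartheta\,|\langle\nu,e_0\rangle|\,dW\ge\tfrac12\int_E\vartheta.\tag{4}$$
Since $W$ has mass at most $a(0)$, it follows that $\operatorname{Per}(\Omega;H)\le\frac12\operatorname{Area}M$.

The maps $w\mapsto-w$, $y\mapsto-y$ and $u\mapsto-u$ are limits of elements of $G_k$. So the union of $\Omega$ with its mirror image in $E$ is symmetric, and Lemma 1 gives $\Omega=\Omega_*$. The lower bounds for $W$ now account for all of its mass, so they are equalities. By (4) on $E$ and Reshetnyak's continuity theorem in $H$,
$$W=(M\cap H)+\tfrac12E .$$
The limits do not depend on the subsequence.

Consequently $r\mapsto F_k(\psi_r\Omega_k'')=\mathbf M(\psi_{r\#}T(\Omega_k''))$ converges to $a$ in $C^2[-3r_0,3r_0]$. For large $k$ it is uniformly concave, with maximum point $r_k\to0$. Set $\Omega_k=\psi_{r_k}\Omega_k''$. Then (a) holds, and
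$$F_k(\Omega_k)=\min\mathfrak m_k,\qquad F_k(\psi_r\Omega_k)\le F_k(\Omega_k)-cr^2\quad(|r|\le r_0).\tag{5}$$

**Proof of (b).** By averaging, it suffices to test with a vector field $Y$ invariant under $G_k$ and $\sigma$. Its flow $\Phi_\lambda$ preserves $\Gamma_k$, by (S2). The homotopy formula therefore gives
$$\Phi_{\lambda\#}T_k=\partial(f_\lambda[\![\mathbb S^n]\!])-[\![D_k]\!],$$
where $f_\lambda$ is integer-valued, $G_k$-invariant, and tends to $1_{\Omega_k}$ in $L^1$ as $\lambda\to0$. So $\Omega_{f_\lambda}$ is admissible for small $\lambda$.

The function $m(\lambda,r)=\mathbf M(\psi_{r\#}\Phi_{\lambda\#}T_k)$ is smooth. Let $r(\lambda)$ maximize it on $[-r_0,r_0]$. By (5), $r(\lambda)\to0$ as $\lambda\to0$. By (2) and (5),
$$m(\lambda,r(\lambda))\ge m(0,0)\ge m(0,r(\lambda)).$$
Letting $\lambda\to0$ from both sides gives $\partial_\lambda m(0,0)=0$. Hence $\delta V_k(Y)=2\,\delta|T_k|(Y)=0$.

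In particular, monotonicity gives $\|V_k\|(B_\rho)\le C\rho^{n-1}$ for all balls.

**Proof of (c).** Suppose $\gamma=F_k(\Omega_k)-F_k(\Omega')>0$. Choose a maximal disjoint family of balls $g_iB_\rho(p)$, $i=1,\dots,N$, with $g_i\in G_k$. Each orbit lies in a product of round spheres of radii at most $1$ and total dimension at most $n-2$. So $N\le C\rho^{2-n}$. The tube $U=G_kB_\rho(p)$ is covered by the balls $g_iB_{3\rho}(p)$. Therefore
$$\mu:=\|T_k\|(U)\le CN\rho^{n-1}\le C\rho,\qquad|U|\le C\rho^2 .$$

Replace $\Omega_k$ by $g_i\Omega'$ in each of the $N$ balls. Average the indicator function of the result over $G_k$, and choose a level set by the coarea formula. This gives an invariant set $\Omega''$, equal to $\Omega_k$ outside a compact subset of $U$, with $F_k(\Omega'')\le F_k(\Omega_k)-N\gamma$.

For small $\rho$ the set $\Omega''$ is admissible. Both $T_k$ and $T(\Omega'')$ have mass at most $\mu$ in $U$. So for $|r|\le r_0$, (5) gives
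$$F_k(\psi_r\Omega'')\le F_k(\psi_r\Omega_k)-N\gamma+C\mu|r|\le F_k(\Omega_k)-N\gamma+C\mu^2 .$$
Minimality yields $N\gamma\le C\mu^2\le CN\rho^n$. ∎

Put $\Sigma_k=\operatorname{spt}V_k$. It contains $\Gamma_k=\operatorname{spt}\partial T_k$.

## 5. Scales larger than $1/k$

In blow-ups centred on $E$ we keep the names $(x,\xi,t)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$ for the coordinates, and we write $\Pi=\{t=0\}$.

**Lemma 3.** *Let $p_k\in E$ with $|x(p_k)|\le3x_0$, and let $\rho_k\to0$ with $k\rho_k\to\infty$. Every limit of $V_k$ rescaled by $1/\rho_k$ about $p_k$ is either $\Pi$ or $\Pi+\Pi'$, where $\Pi'$ is a hyperplane perpendicular to $\Pi$. The second case requires $x(p_k)\to0$.*

*Proof.* The limit $V$ is stationary and integral. By monotonicity and Proposition 2(a), its density at infinity is at most $2$, and at most $1$ unless $x(p_k)\to0$. By (S1) its support contains $\Pi$. So $V-\Pi$ is a stationary integral varifold with density at most $1$ at infinity. It is therefore zero or a hyperplane $\Pi'$.

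By (S1) and (S2), each point of $\Pi$ is fixed by a symmetry of $V$ that reverses $t$. Hence $\Pi'$ is perpendicular to $\Pi$ or equal to it.

Suppose $V=2\Pi$. We may assume $p_k\in\Gamma_k$. By (S2), in a ball centred at $p_k$, the current $T_k$ carries half the mass of $V_k$, and $D_k$ has half the area of $E$. So the rescaled mass of $T_k$ in $B_r$ tends to $\operatorname{Area}(\Pi\cap B_r)$. The rescaled sets $\Omega_k$ tend to $\emptyset$ or to $\{t>0\}$. For generic $r$, replacing $\Omega_k$ by this limit in $B_r$ gives mass $\frac12\operatorname{Area}(\Pi\cap B_r)+o(1)$ in $\overline{B_r}$. This contradicts Proposition 2(c). ∎

It follows that there is $R_0\ge1$ such that, for large $k$, the part of $V_k$ in $\{|x|\le2x_0,\ |t|\ge R_0/k\}$ is smooth, has multiplicity one, and lies in $\{|x|<x_0/4\}$. Otherwise there would be offending points with $k|t|\to\infty$. If $t\to0$, blow up at scale $|t|$ and apply Lemma 3 and Allard's theorem. If not, apply Allard's theorem to $V_k\to E+M$.

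Let $\eta>0$ be small. It will be fixed in Proposition 5, and until then constants do not depend on it. Let $s_k$ be the least $s\ge R_0/k$ such that the normal line of $\Sigma_k$ makes an angle at most $\eta$ with $\partial_x$ throughout $\{|x|\le2x_0,\ |t|>s\}$. Allard's theorem gives $s_k\to0$.

Projection along $x$-lines makes this part of $\Sigma_k$ a covering of $M\cap\{|t|>s_k\}$. It has one sheet, since it has one far from $L$. So it is a graph
$$x=h(\xi,t),\qquad|\nabla h|\le C\eta\le1,\qquad\sup|h|\to0 .$$

Let $s=s(k)\ge s_k$ with $s\to0$. By (S2), $h(\xi,s)=h(\xi,-s)$ when $\varphi(\xi)=0$. So by (S1),
$$|h(\xi,s)-h(\xi,-s)|\le C/k\quad\text{for all }\xi.\tag{6}$$
Put $d=x-h(\xi,s)$.

**Lemma 4.** *There is $K_0$ such that, for large $k$, the part of $V_k$ in $\{|x|\le x_0,\ |d|\ge K_0s,\ |t|\le2s\}$ is a smooth graph $t=f(x,\xi)$ of multiplicity one, with*
$$|f|\le s,\qquad f=0\text{ on }\Gamma_k,\qquad|\nabla f|\le Cs^2/d^2 .$$

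*Proof.* By (6) and the Lipschitz bound, the ball of radius $c|d|$ about $(x,\xi,0)$ misses the graph of $h$. In this ball, $\Sigma_k$ therefore lies in $\{|t|\le s\}$.

If $K_0$ and $k$ are large, the rescaled $V_k$ in this ball is as close as we wish to $E$ with multiplicity one. This follows by contradiction from Lemma 3 if the radii tend to zero, and from Proposition 2(a) if they do not. Allard's theorem gives the graph, and interior estimates give $|\nabla f|\le Cs/|d|$.

Since $f$ vanishes on $\Gamma_k$, (S1) improves the height bound to $|f|\le Cs/(k|d|)\le Cs^2/|d|$. A second interior estimate proves the lemma, after increasing $K_0$. ∎

**Proposition 5.** *If $\eta$ is small enough, then $ks_k$ is bounded.*

*Proof.* Take $s=s_k$. Extend $h$ across the strip $\{|t|\le s\}\subset M$ by linear interpolation in $t$. By (6) the extension is uniformly Lipschitz. It is invariant under $w\mapsto e^{2\pi i/k}w$, and hence orthogonal to $\ker J$.

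*Step 1: an equation for $h$.* We claim that for smooth $\zeta$ on $M$,
$$\int_M\big(\langle\nabla h,\nabla\zeta\rangle-2(n-1)h\zeta\big)=\int\langle\nabla\zeta,d\mu_1\rangle+\int\zeta\,d\mu_0,\tag{7}$$
where the measures $\mu_0,\mu_1$ have two properties.

* On $\{|t|>s\}$ they have densities $Q_i(\cdot,h,\nabla h)$, where the $Q_i$ are fixed smooth functions vanishing to second order at $(h,\nabla h)=0$.
* Their restrictions to the strip have total variation at most $Cs^{n-1}$ on each ball of radius $s$.

Extend $\zeta$ constantly along $x$-lines and use $\delta V_k(\zeta Z)-\delta E(\zeta Z)=0$. On a hyperplane $S$ with unit normal $\nu$,
$$\operatorname{div}_S(\zeta Z)=\zeta\operatorname{div}_SZ-\langle\nabla\zeta,\nu\rangle\langle Z,\nu\rangle .$$
The graph of $h$ contributes the first variation of its area. This is the left side of (7) over $\{|t|>s\}$, up to the quadratic terms $Q_i$. The left side of (7) over the strip defines measures with the required bound. So do the parts of $V_k$ and $E$ in $\{|t|\le s,\ |d|\le K_0s\}$, by the mass bound.

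On $\{|d|>K_0s\}$, compare the graph of $f$ with $E$ at the same $(x,\xi)$. We have $|\langle Z,\nu\rangle|\le C|\nabla f|$. The coefficients of $\zeta$, including area elements, differ by $O(|f|+|\nabla f|)$. Finally, $\zeta(\xi,f)-\zeta(\xi,0)=\int_0^f\partial_t\zeta\,dt$. Over each $\xi$, these errors define measures on $\{|t|\le s\}$ of total variation at most
$$C\int(|f|+|\nabla f|)\,dx\le Cs,$$
by Lemma 4. This proves the claim.

*Step 2: decay.* Put $\tau=\min(|t|,1)$, which is comparable to the distance from $L$. Let
$$N=\sup_{|t|>s}\,(\tau/s)^{1/2}\,(|h|+|\nabla h|)<\infty .$$
For large $k$ we have $|h|+|\nabla h|\le C\eta$ on $\{|t|>s\}$. So $|Q_i|\le C\eta N(s/\tau)^{1/2}$. Every ball of radius $\rho\ge cs$ therefore satisfies
$$|\mu_i|(B_\rho)\le C(1+\eta N)\,s^{1/2}\rho^{\,n-3/2}.\tag{8}$$

Represent $h$ using (7) and the Green kernel $\mathcal G$ of $J$ on $(\ker J)^\perp$. Since $\dim M=n-1\ge3$, it satisfies
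$$|\nabla_p^i\nabla_q^j\mathcal G(p,q)|\le C\operatorname{dist}(p,q)^{3-n-i-j}.$$
Fix $p$ with $\tau=\tau(p)\ge4s$, and split the $\mu_i$ with a cutoff at distance comparable to $c\tau$ from $p$.

Summing (8) over dyadic annuli shows that the far part contributes at most $C(1+\eta N)(s/\tau)^{1/2}$ to $|h(p)|+|\nabla h(p)|$.

Near $p$, interior estimates for the minimal surface equation give $\tau|\nabla^2h|\le CN(s/\tau)^{1/2}$. Hence $|Q_i|+\tau|\nabla Q_i|\le C\eta N(s/\tau)^{1/2}$. After one integration by parts, the near part contributes at most $C\eta N(s/\tau)^{1/2}$.

Where $s<\tau\le4s$, the quantity defining $N$ is at most $C$. Thus $N\le C(1+\eta N)$. Fix $\eta$ with $C\eta\le\frac12$. We obtain
$$|\nabla h|\le C(s_k/\tau)^{1/2}.\tag{9}$$

*Step 3.* Suppose $ks_k\to\infty$. By the definition of $s_k$, there are points of $\Sigma_k$ with $s_k/2<|t|\le s_k$ at which the normal line makes an angle greater than $\eta$ with $\partial_x$. Blow up at scale $s_k$ about their projections to $E$. By Lemma 3 the limit is $\Pi+\Pi'$, and the convergence is smooth away from $\Pi$. So the normal of $\Pi'$ makes an angle at least $\eta$ with $\partial_x$. But by (9), the slope of $\Pi'$ is at most $C|t|^{-1/2}$ for all large $|t|$. This is a contradiction. ∎

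From now on fix $R>\sup ks_k$, and put $s=R/k$ and $K=K_0R$.

## 6. The scale $1/k$

Let $\kappa=\sqrt{n-1}$. Let $\mathcal D$ be the family of sets $D=\mathbb R_x\times D'\subset\Pi$, where $D'\subset\mathbb R^{n-2}$ is congruent to
$$\{\cos\kappa\xi_1>0\}\qquad\text{or, if }n\ge5,\qquad\{\xi_2\cos\kappa\xi_1+\xi_3\sin\kappa\xi_1>0\}.$$
The boundary $\Gamma=\partial D$ is a union of parallel planes, or a helicoid times a Euclidean space. The family $\mathcal D$ is compact under local smooth convergence. Both $D$ and $\Pi\setminus D$ occupy a definite fraction of every cube of a fixed large size.

Blow-ups of $D_k$ at scale $1/k$, about points approaching $L$, belong to $\mathcal D$. The helicoid occurs when $k|y|$ stays bounded at the centres.

Call $(\Omega,D)$ a **model** if $\Omega\subset\{t>0\}$, $D\in\mathcal D$, and the following hold with the constants of Section 5.

**(M1)** $T=\partial[\![\Omega]\!]-[\![D]\!]$ is area-minimizing in $\mathbb R^n$.

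**(M2)** In $\{t>R\}$ we have $\Omega=\{x>h(\xi,t)\}$, with $h$ 1-Lipschitz. Put $d=x-h(\xi,R)$.

**(M3)** On $\{|d|>K\}\subset\Pi$ there is a solution $f$ of the minimal surface equation with $|f|\le R$, $|\nabla f|\le C/d^2$ and $f|_\Gamma=0$. In $\{|d|>K,\ t\le R\}$, the support of $T$ lies in the graph of $f$, and
$$\Omega=\{0<t<f\}\ \text{ where }d<-K,\qquad\Omega=\{t>f^+\}\ \text{ where }d>K.$$

Every blow-up of $(\Omega_k,D_k)$ at scale $1/k$, about points $p_k\in\Gamma_k$ with $k|d(p_k)|$ bounded, is a model. Indeed, the error in Proposition 2(c) disappears after rescaling. The usual comparison across a generic sphere then shows that the mass measures converge and that $\Omega$ minimizes among subsets of the half-space. Folding as in (2) gives (M1). Section 5 gives (M2) and (M3).

Call $(\emptyset,D)$ and $(\{t>0\},D)$ the *trivial pairs*. A sequence of models subconverges to a model if $d(0)$ stays bounded. If $d(0)\to-\infty$ or $+\infty$, then $f\to0$ locally, and the limit is the first or second trivial pair respectively. In all cases the supports converge locally in the Hausdorff sense. By Hardt–Simon, each $T$ is a smooth hypersurface with boundary near $\Gamma$. By Allard, the convergence is $C^1$ there.

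**Proposition 6.** *In every model, $\operatorname{spt}T$ is a smooth hypersurface with boundary $\Gamma$. Let $\nu$ be its unit normal pointing into $\Omega$, and let $\nu_x=\langle\nu,\partial_x\rangle$. Then $t$ and $\nu_x$ are positive off $\Gamma$, and both vanish on $\Gamma$ with nonzero gradient.*

*Proof.* We use the sliding method [BN]. Put $S=\operatorname{spt}T\cap\{t>0\}$ and $e=\partial_x$.

*Step 1: $\operatorname{spt}T$ meets $\Pi$ only along $\Gamma$, and transversally.*

If $\operatorname{spt}T$ meets a component $Q$ of $\Pi\setminus\Gamma$, it contains $Q$, by Solomon–White. Since $Q$ is a union of $x$-lines, (M3) and analyticity give $f\equiv0$ on both regions $\{\pm d>K\}$. The region $d<-K$ then forces $Q\subset D$, while the region $d>K$ forces $Q\subset\Pi\setminus D$. This is a contradiction. Transversality is Hopf's lemma for the harmonic function $t$.

It follows that $\Omega$ fills the half-space near $D$ and is empty near $\Pi\setminus\overline D$. Hence
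$$\{f>0\}=D\ \text{ in }\{d<-K\},\qquad\{f>0\}=\Pi\setminus\overline D\ \text{ in }\{d>K\}.\tag{10}$$

*Step 2: $S$ is connected.*

By (M2), it suffices to exclude a component contained in $\{t\le R\}$. Such a component is stationary in $\{t>0\}$. Let $t_0\in(0,R]$ be the supremum of $t$ on it. Translate parallel to $\Pi$ along a maximizing sequence and take a limit. By Solomon–White, the plane $\{t=t_0\}$ lies in the support of a model or of a trivial pair. This is impossible for a trivial pair. For a model it contradicts (M3), since $f=0$ on $\Gamma$.

*Step 3: strict comparison.*

Let $\Omega'\subsetneq\Omega''$ have the same $D$, where one is a model and the other is a model or trivial. We claim that their supports meet only along $\Gamma$, and have different tangent half-planes at every point of $\Gamma$.

If one pair is trivial, this is Step 1. If both are models, interior contact or boundary tangency makes $S'$ and $S''$ coincide locally, by Simon's theorem or Hopf's lemma. The contact set is then nonempty, open and closed. Step 2 gives $\Omega'=\Omega''$, a contradiction.

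This has the following consequence.

$(*)$ *If models $(\Omega_j',D_j)$ and $(\Omega_j'',D_j)$ converge to such $\Omega'$ and $\Omega''$, then $\Omega_j'\subset\Omega_j''$ on any given compact set for large $j$.*

Near $\Gamma$, the two sets are wedges adjacent to $D_j$. They converge in $C^1$ to wedges with strictly ordered angles, so they are nested. Any other point has a neighbourhood missing one of the two limit supports. There, for large $j$, either $\Omega_j'$ is empty or $\Omega_j''$ fills the half-space. This proves $(*)$.

*Step 4: let $\lambda>0$. If $\Omega+\lambda e\subset\Omega$ holds in*
$$\mathcal B_\lambda=\{t\le R,\ \min(|d|,|d-\lambda|)\le K+1\},$$
*then it holds everywhere.*

It holds in $\{t>R\}$ by (M2), and over $\{K<d<\lambda-K\}$ by (10).

On $\{d<-K\}$ put $f_\lambda=f(\cdot-\lambda e)$ and $g=1_D\,(f_\lambda-f)^+$. This function is bounded and Lipschitz. By hypothesis it vanishes where $d\ge-K-1$, so we may extend it by zero to $\Pi$. The difference $f_\lambda-f$ solves a uniformly elliptic equation in divergence form. Testing that equation with $g\zeta^2$, where $\zeta(p)=\exp(-\epsilon|p|)$ and $0<\epsilon\le1$, gives
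$$\int|\nabla g|^2\zeta^2\le C\epsilon^2\int g^2\zeta^2 .$$
Since $g$ vanishes on $\Pi\setminus D$, the Poincaré inequality on cubes of fixed size gives
$$\int g^2\zeta^2\le C\int|\nabla g|^2\zeta^2 .$$
For small $\epsilon$ we get $g=0$, which is the required inclusion. On $\{d>\lambda+K\}$, argue in the same way with $g=1_{\Pi\setminus D}(f-f_\lambda)^+$.

*Step 5: $\Omega+\lambda e\subset\Omega$ for all $\lambda>0$.*

Suppose not, and let $\lambda_*\in(0,\infty]$ be the supremum of the values for which the inclusion fails. Choose such values $\lambda_j\to\lambda_*$. By Step 4, the set $(\Omega+\lambda_je)\setminus\Omega$ has a density point $q_j\in\mathcal B_{\lambda_j}$. Translate parallel to $\Pi$ so that $q_j$ lies over the origin. Let $\Omega'$ and $\Omega''$ be the limits of the translates of $\Omega+\lambda_je$ and of $\Omega$.

If $\lambda_*<\infty$, the inclusion holds at $\lambda_*$ by continuity. So $\Omega'=\Omega''+\lambda_*e\subset\Omega''$. Both are models, and they are distinct by (M2).

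If $\lambda_*=\infty$, then either $\Omega'=\emptyset$ and $\Omega''$ is a model, or $\Omega'$ is a model and $\Omega''=\{t>0\}$.

In every case, $(*)$ contradicts the choice of $q_j$.

*Step 6: conclusion.*

By Steps 3 and 5, $S$ is disjoint from all its nontrivial translates in the direction $e$. So near each point of $S$, the set $\Omega$ is the epigraph in the $x$ direction of a locally bounded function. This function minimizes area, so it is smooth [Gi, Chapter 14].

The function $\nu_x\ge0$ solves the Jacobi equation and is therefore superharmonic. It is positive where $t>R$, and hence on the connected hypersurface $S$. It vanishes on $\Gamma$ because $e$ is tangent to $\Gamma$. Hopf's lemma completes the proof. ∎

**Corollary 7.** *For large $k$, $\Sigma_k$ is a smooth, closed, connected, embedded minimal hypersurface, and $V_k$ has multiplicity one. It bounds $\widehat\Omega_k=\Omega_k\cup\sigma(H\setminus\Omega_k)$. Let $\nu$ point into $\widehat\Omega_k$. For each fixed $K'$ and all large $k$, the following holds in $\{|t|\le s,\ |d|\le K'/k\}$:*

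$(\dagger)$ *$\Sigma_k$ meets $E$ transversally and exactly along $\Gamma_k$, and $\nu_x/t$ extends to a smooth positive function on $\Sigma_k$.*

*Proof.* Blow up at scale $1/k$ about any points $p_k\in\Gamma_k$ with $k|d(p_k)|$ bounded. The limit of $V_k$ is $|T|+\iota_\#|T|$, where $T$ comes from a model and $\iota$ is the limit of $\iota_{p_k}$. This varifold is stationary. By Proposition 6 it has density one everywhere on its support. So it is smooth, and the convergence is smooth, by Allard's theorem.

Hence $V_k$ is smooth with multiplicity one in the stated region. Section 5 and Allard's theorem away from $L$ cover the rest of $\mathbb S^n$. Connectedness is Frankel's theorem [Fr]. Modulo $2$ we have $\partial\widehat\Omega_k=T_k+\sigma_\#T_k$, so $\Sigma_k$ bounds $\widehat\Omega_k$.

On the blow-up limit, $t$ and $\nu_x$ have the same sign and vanish exactly on $\Gamma$, with nonzero gradients. On $\Sigma_k$, both functions vanish on $\Gamma_k$, because $\partial_x$ is tangent to $\Gamma_k$. Smooth convergence now gives $(\dagger)$. ∎

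## 7. The topology of $\Sigma_k$

Fix a large $k$.

**The comparison sphere.** Choose a smooth radial function $A(w)$ on the closed unit disk that equals $x|w|^k\cos\alpha_0$ for $|x|\le x_0$, has no zeros outside $\{x=0\}$, and is constant near $w=0$. Put
$$S_\varepsilon=\{A(w)z+\varepsilon\operatorname{Re}(\bar w^ky)=0\}=\{\langle v,\mathbf n(w)\rangle=0\},\qquad\mathbf n(w)=(\varepsilon w^k,0,A(w)).$$
The vector $\mathbf n(w)$ never vanishes. Since the disk is contractible, there is a smooth map $w\mapsto\mathcal R(w)\in SO(n-1)$ with $\mathcal R(w)e_z=\mathbf n/|\mathbf n|$. The diffeomorphism $(w,v)\mapsto(w,\mathcal R(w)v)$ of $\mathbb S^n$ maps $E$ onto $S_\varepsilon$. So $S_\varepsilon$ is diffeomorphic to $S^{n-1}$.

For $|x|\le x_0$, the equation of $S_\varepsilon$ is
$$xt+\varepsilon\varphi(\xi)=0 .$$

**Straightening.** Let $h_0(\xi)=\frac12(h(\xi,s)+h(\xi,-s))$. By (6), it differs from $h(\xi,s)$ by $O(1/k)$. Let $\chi_1$ be a fixed even cutoff function equal to $1$ on $[-1,1]$. Since $\sup|h_0|$ is small, the map
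$$(x,\xi,t)\mapsto\big(x-\chi(x)\chi_1(t)h_0(\xi),\,\xi,\,t\big)$$
is a diffeomorphism of $\mathbb S^n$. It preserves $\Gamma_k$, the oriented $x$-lines, and property $(\dagger)$.

Let $\Sigma$ be the image of $\Sigma_k$, and let $\ell$ be a sufficiently large fixed multiple of $1/k$. Then $\Sigma$ is covered by two pieces.

* The *wings* form a graph over $E\cap\{|x|\ge\ell\}$. We use a fixed antipodally invariant tubular neighbourhood of $E$ whose fibres are $t$-lines for $|x|\le x_0$.
* The *core* consists of the parts of $\Sigma$ in $\{|x|\le4\ell,\ |t|\le s\}$ and in $\{|x|\le x_0,\ |t|>s\}$. The first part satisfies $(\dagger)$. The second is a graph over $M\cap\{|t|>s\}$.

On the core, $t$ is a defining function for $\Gamma_k$, and $\varphi$ vanishes on $\Gamma_k$. So
$$b=-\varphi/t$$
is a smooth bounded function on the core. It is also smooth where $t=\pm\infty$, because $\varphi/t=\operatorname{Re}(\bar w^ky)/(|w|^kz\cos\alpha_0)$.

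**Adjusting the wings.** On the overlap $\ell\le|x|\le4\ell$, the wings are given by $t=f(x,\xi)$. By $(\dagger)$, the functions $f$ and $\varphi$ have the same zero set, and both vanish to first order. So $b=b(x,\xi)$ is nowhere zero there, and $f=-\varphi/b$.

The side into which $\nu$ points meets $E$ in $\{\varphi>0\}$. It lies above the wing for $x>0$ and below it for $x<0$. Hence $b$ has the sign of $x$. Moreover, $\nu_x/t$ is a positive multiple of $-\operatorname{sgn}(x)\,\partial_xf/f=\partial_xb/|b|$. Thus $\partial_xb>0$ on the overlap.

Choose $\varepsilon$ so small that $\varepsilon|b|<\ell$ on the whole core, and that $S_\varepsilon\cap\{|x|\ge\ell\}$ is a small graph over $E\cap\{|x|\ge\ell\}$. Let $\beta$ be a smooth nondecreasing function of $|x|$, equal to $0$ for $|x|\le2\ell$ and to $1$ for $|x|\ge3\ell$. On the overlap put
$$b_1=(1-\beta)b+\beta x/\varepsilon .$$
Then $b_1$ has the sign of $x$, $|b_1|\ge|b|$, and
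$$\partial_xb_1=(1-\beta)\partial_xb+\beta/\varepsilon+(\partial_x\beta)(x/\varepsilon-b)>0 .$$

Replace the wings by the graph $t=-\varphi/b_1$ on the overlap, and by $S_\varepsilon$ for $|x|\ge3\ell$. We have exchanged one graph for another, so the resulting hypersurface $\Sigma'$ is diffeomorphic to $\Sigma$. Property $(\dagger)$ persists. Write $b$ again for $-\varphi/t$ on the core of $\Sigma'$.

**The diffeomorphism.** Define $\Theta:\Sigma'\to S_\varepsilon$ by
$$\Theta(x,\xi,t)=(\varepsilon b,\xi,t)$$
on the core, and as the identity on the part $|x|\ge3\ell$ of the wings. The two definitions agree where both apply, since $\varepsilon b=x$ there.

On the core away from $\Gamma_k$, the map $\Theta$ is the projection along $x$-lines between two hypersurfaces transverse to those lines. So it is a local diffeomorphism there.

Near a point of $\Gamma_k$ in the core, choose coordinates $\xi=(\varphi,\xi')$. By $(\dagger)$, the functions $(x,\xi',t)$ are coordinates on $\Sigma'$, which has the equation
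$$\varphi+t\,b(x,\xi',t)=0 .$$
So $\nu_x/t$ is a nonzero multiple of $\partial_xb$, and hence $\partial_xb\ne0$. The functions $(x,\xi',t)$ are also coordinates on $S_\varepsilon$. In these coordinates $\Theta=(\varepsilon b,\xi',t)$, which is a local diffeomorphism.

Thus $\Theta$ is a local diffeomorphism from a closed connected manifold to the simply connected manifold $S_\varepsilon$. It is therefore a diffeomorphism, and $\Sigma_k$ is diffeomorphic to $S^{n-1}$.

**End of the proof of the Theorem.** Corollary 7 gives smoothness, embeddedness and minimality. Proposition 2(a) gives $\Sigma_k\to E+M$, and with it the area bound. If infinitely many $\Sigma_k$ were congruent, compactness of $O(n+1)$ would make $E+M$ a smooth embedded hypersurface, which it is not. So each congruence class contains only finitely many $\Sigma_k$.

For even $k$, the antipodal map lies in $\sigma G_k$ and so preserves $\Sigma_k$. It preserves $x$, $h_0$ and $b$, and it reverses $t$ and $\varphi$. Moreover $\mathbf n(w)$ is a smooth function of $w^2$, so $\mathcal R$ can be chosen even. All the diffeomorphisms of this section then commute with the antipodal map. Hence $\Sigma_k/\{\pm1\}$ is diffeomorphic to $\mathbb{RP}^{n-1}$. ∎
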